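# Gaussian eigenvectors and GOE statistics throughout the absolutely continuous phase of sparse random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Schrödinger operators on random graphs of bounded average degree. These include the Erdős–Rényi graph $G(N,d/N)$ with fixed $d$, and the Anderson model on a random regular graph at arbitrary disorder. At typical energies in the absolutely continuous spectrum of the limiting tree, we prove that the eigenvalues converge to the $\mathrm{Sine}_1$ process and the eigenvectors to independent Gaussian waves, with no loss of mass. At typical energies outside it, eigenvectors concentrate on $o(N)$ vertices. The proof has no small parameter.

## 1. Introduction

### Previous results

Bourgade, Huang and Yau [BHY] proved that bulk eigenvectors of sparse random graphs are asymptotically Gaussian when the degree grows like a power of $N$. For $G(N,d/N)$, GOE statistics are now known for $d\ge(\log N)^{2+\kappa}$ by Henheik and Knowles [HK]. Delocalization is known for $d\gg\sqrt{\log N}$ by Alt, Ducatez and Knowles [ADK]. For large constant $d$, Mirlin and Fyodorov [MF] predicted GOE statistics, and Arras and Bordenave [AB] proved that the limiting tree has absolutely continuous spectrum.

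For regular graphs of fixed degree, Backhausz and Szegedy [BS] proved that eigenvectors are Gaussian waves of some variance in $[0,1]$. Dembo and McKenzie [DM] extended this to finite cone type. Bulk universality for fixed-degree regular graphs was proved by OpenAI [O1] and by He, Huang and Wang [HHW], who also showed that the variance is one.

For the Anderson model on regular graphs, GOE statistics are known for sufficiently weak uniform disorder [O2]. Weaker forms of delocalization were proved in [AS, LL]. The tree has absolutely continuous spectrum at weak disorder [Kl], and also far beyond that regime [AW, AgL]. Physicists have disputed whether this whole phase is ergodic on the finite graph, or whether it contains a "non-ergodic extended" part [DAKS, TMS].

We prove Gaussianity and universality in the whole absolutely continuous phase, for all these models at once.

### Results

Let $\mathsf G_N$ be a uniform simple graph on $[N]$ with degrees $d_x$. Let $H_N$ be its adjacency matrix plus a real diagonal potential $(V_x)$, and put $G(z)=(H_N-z)^{-1}$. We assume:

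- **(A1)** The empirical law of $(d_x,V_x)$ converges to the law of a pair $(D,V)$, and $\sum_x d_x^2=O(N)$.
- **(A2)** $\mathbb E D(D-2)>0$, and $\mathbb E|V|^\epsilon<\infty$ for some $\epsilon>0$.
- **(A3)** Either $D\ge2$ almost surely, or $V$ takes countably many values.

Assumption (A3) only prevents small components from contributing eigenvalues at typical energies. By conditioning on degrees and potentials, our results apply to $G(N,d/N)$ for $d>1$. They also apply to $d$-regular graphs, $d\ge3$, with any i.i.d. potential having a finite moment of some positive order.

The local limit is the unimodular Galton–Watson tree $(T,o)$. Its root has degree and potential $(D,V)$, and the other vertices have the $D$-biased law, independently. Let $H$ be the corresponding operator, $g(z)=(H-z)^{-1}$, $\mu_o$ the spectral measure at the root, and $\mu=\mathbb E\mu_o$. For almost every $E$ put
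$$C=C(E)=\operatorname{Im}g(E+i0),\qquad \rho(E)=\pi^{-1}\mathbb E\,C_{oo},\qquad \Sigma=\{E:\rho(E)>0\}.$$
Thus $\rho$ is the density of $\mathbb E\mu_o^{\rm ac}$, and $\Sigma$ is the absolutely continuous phase.

The *profile* of $X:[N]\to\mathbb R^m$ is the law of the marked rooted graph $(\mathsf G_N,o,X)$, with the graph and $X$ fixed and $o$ uniform. Let $\operatorname{dist}$ metrize local weak convergence. Let $\nu_E^m$ be the law of $(T,o,\psi_1,\dots,\psi_m)$, where given $T$ the $\psi_j$ are independent centred Gaussian fields with covariance $C/(\pi\rho(E))$.

Fix any measurable real orthonormal eigenbasis of $H_N$. Given $E$, number the eigenpairs $(\lambda_k,u_k)$ by increasing distance from $E$. We say that $W_N(E)\to0$ *in measure* on a set if $\int_A\mathbb E\min(1,|W_N(E)|)\,dE\to0$ for each bounded Borel subset $A$ of it.

**Theorem 1.** Assume (A1)–(A3).

**(a)** Let $\mathrm{Sine}_1$ be the GOE bulk process of intensity one. For every bounded, vaguely continuous $F$,
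$$\mathbb E F\Big(\sum_k\delta_{N\rho(E)(\lambda_k-E)}\Big)-\mathbb EF(\mathrm{Sine}_1)\to0\quad\text{in measure on }\Sigma.$$

**(b)** For every $m$, the profile $\nu_{N,E}$ of $\sqrt N(u_1,\dots,u_m)$ satisfies $\operatorname{dist}(\nu_{N,E},\nu^m_E)\to0$ in measure on $\Sigma$.

**(c)** For all $R,M>0$,
$$\sum_{k:\,|\lambda_k-E|\le R/N}\ \sum_x\min\big(u_k(x)^2,M/N\big)\to0\quad\text{in measure on }\mathbb R\setminus\Sigma.$$

Couple $(\mathsf G_N,o)$ with $(T,o)$ so that all balls around the root converge. A main ingredient is a local law on every scale above the level spacing.

**Theorem 2.** If $\eta_N\to0$ and $N\eta_N\to\infty$, then $G_{xy}(E+i\eta_N)-g_{xy}(E+i0)\to0$ in measure on $\Sigma$, for $x,y$ in any fixed ball around the root.

Call $u_k$ an *$\epsilon$-Gaussian wave* if the profile of $\sqrt Nu_k$ is within $\epsilon$ of $\nu_E^1$ for some $E\in\Sigma$ with $|E-\lambda_k|<\epsilon$.

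**Corollary 3.** For each interval $J$ and $\epsilon>0$, with probability tending to one, at least $N(\int_J\rho-\epsilon)$ eigenvectors with eigenvalue in $J$ are $\epsilon$-Gaussian waves.

For $G(N,d/N)$, [AB] proves that $\int\rho\to1$ as $d\to\infty$. Hence **at large constant degree, GOE statistics and Gaussian eigenvectors hold on a set of energies carrying an arbitrarily large fraction of the spectrum**. For the Anderson model, **the absolutely continuous phase contains no non-ergodic part of positive measure, at any disorder**.

The convergence is in measure in the energy, so it holds at almost every fixed energy along subsequences. Exceptional energies are unavoidable for $G(N,d/N)$, where $\mu$ has a dense set of atoms. In their narrower settings, [O1, O2, HHW] treat every fixed energy in their range, which we do not recover. We claim no rates, no $\ell^\infty$ bounds, and no eigenvalue statistics outside $\Sigma$.

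### Method and credits

Section 3 shows that no singular spectrum contributes on $\Sigma$. Section 4 proves the local law by moving the spectral parameter along a stopped Brownian path. Its Jensen step is related to [ASW] and uses the invariant weights of [AS].

Section 5 extends the entropy and heat-flow method of [BS] to a random environment, using type counting as in [BC]. Section 6 deduces the eigenvector statements.

Section 7 identifies $\mathrm{Sine}_1$ without Dyson Brownian motion or loop equations. Rotations and one switching force the Cayley transform of a normalized resolvent block to be a COE matrix. The eigenvalues are then read off from large blocks, as in [BO]. Noise with covariance $\operatorname{Im}G$, and the idea of combining rotations with switchings, also appear in [HHW].

## 2. Preliminaries

### The graph

Number the half-edges at each vertex in a uniformly random order. Then $\mathsf G_N$ is a uniform pairing of half-edges conditioned to be simple. This event has probability bounded below [Ja], so convergence in probability may be checked without the conditioning.

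We keep the numbering as part of every graph, including $T$. It gives canonical labels to the vertices near a root, and we use the same labels in $\mathsf G_N$ and $T$.

The graphs converge locally in probability to $T$, and $H$ is almost surely essentially self-adjoint on finitely supported vectors [Bo]. Hence $G_{xy}\to g_{xy}$ locally uniformly on $\mathbb C_+$, and the empirical spectral measure converges to $\mu$.

Local limits of uniformly rooted marked graphs satisfy the mass transport principle $\mathbb E\sum_x f(o,x)=\mathbb E\sum_x f(x,o)$. In particular, an almost sure property of the root holds at every vertex [AlL].

Let $\mathcal C_N$ be the largest component, and let $\theta=\mathbb P(|T|=\infty)>0$.

**Lemma 4.** We have $|\mathcal C_N|/N\to\theta$ in probability. For each $\epsilon>0$ there is $\delta>0$ such that, with probability tending to one, every vertex set $\mathcal V$ with at most $\delta N$ boundary edges satisfies $\min(|\mathcal C_N\cap\mathcal V|,|\mathcal C_N\setminus\mathcal V|)\le\epsilon N$.

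*Proof.* Bollobás and Riordan [BR] give $c>0$ with the following property for large $N$. If a degree sequence has $n_j$ entries equal to $j$ and $\sum_j j|n_j/N-\mathbb P(D=j)|<c$, then the largest component of the uniform graph has size within $\epsilon N/2$ of $\theta N$, except with probability $e^{-cN}$.

Given that a uniform pairing contains a specified set of at most $\delta N$ pairs, the rest is uniform. Removing those pairs changes the sum above by $O(\sqrt\delta)$. A graph has $e^{O(\delta\log(1/\delta))N}$ such edge sets. So for small $\delta$, a first moment bound shows that deleting any $\delta N$ edges leaves a component of size at least $(\theta-\epsilon/2)N$ inside $\mathcal C_N$. Apply this to the boundary of $\mathcal V$. ∎

It follows that the events $\{o\in\mathcal C_N\}$ and $\{|T|=\infty\}$ agree with probability tending to one.

### The tree

For $x\ne y$, let $\Gamma_{xy}=g_{xx}-g_{xy}^2/g_{yy}$. This is the Green function at $x$ after deleting $y$. For a finite subtree $B$, Schur's formula gives
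$$g|_B=M^{-1},\qquad \operatorname{Im}g|_B=M^{-1}\Lambda\overline M^{-1},\tag{1}$$
where
$$M=H_B-z-\operatorname{diag}\Big(\sum_{a\sim x,\,a\notin B}\Gamma_{ax}\Big)_{x\in B},\qquad \Lambda=-\operatorname{Im}M\ge0.$$

Call $E$ *regular* if the following hold almost surely:

- all $g_{xy}(E+i0)$ exist and are finite;
- all $g_{xx}(E+i0)$ and $\Gamma_{xy}(E+i0)$ are nonzero;
- $E$ is not an eigenvalue of $H_B$ for any finite subtree $B$.

By the boundary theory of Herglotz functions and Fubini's theorem, almost every $E$ is regular.

For $a\sim x$, the *branch* of $a$ is its component in $T-x$. At a regular energy, $\operatorname{Im}\Gamma_{ax}$ vanishes exactly when it vanishes for all child branches. The probability of this is a fixed point of the offspring generating function, so it equals $1$ or the extinction probability. Thus, for regular $E\in\Sigma$, almost surely
$$\operatorname{Im}\Gamma_{ax}(E+i0)>0\iff\text{the branch of $a$ is infinite.}\tag{2}$$

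A *branch point* is a vertex with at least three infinite branches. Almost surely every ray contains infinitely many branch points. Hence removing them leaves finite components, each adjacent to at most two branch points.

Write $x\approx y$ for consecutive branch points. This defines a tree of minimum degree at least three, the *kernel*. At regular $E$, eliminating the finite components turns $(H-E)\psi=0$ into
$$U_x\psi_x+\sum_{y\approx x}t_{xy}\psi_y=0.\tag{3}$$
The numbers $U_x$ and $t_{xy}=t_{yx}$ are real and nonzero, since up to sign they are ratios of products of determinants $\det(H_B-E)$. The values on the kernel determine the solution. In particular, if $a$ is the neighbour of $x$ towards $y\approx x$, then $\psi_a$ equals $t_{xy}\psi_y$ plus a fixed multiple of $\psi_x$.

Call a complex symmetric matrix $g'$ on $T$ a *Green matrix at $E$* if:

- all $g'_{xx}$ and all the associated $\Gamma'_{xy}$ are nonzero;
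- on each ball $B_r(o)$, it is the inverse of $H_{B_r}-E-\mathcal S_r$, where $\mathcal S_r$ is diagonal, is supported at distance $r$ from $o$, and has $\operatorname{Im}\mathcal S_r\ge0$.

An example is $g(E+i0)$. On a finite tree it is the only one.

All entries of a Green matrix are nonzero, because $g'_{xv}=-\Gamma'_{xy}g'_{yv}$ when $y$ is the neighbour of $x$ towards $v$. By the second formula in (1), **$\operatorname{Im}g'_{xx}$ is therefore positive for all $x$ or for none**. On the kernel, Schur's formula gives, for every Green matrix,
$$\frac1{g'_{xx}}=U_x-\sum_{v\approx x}t_{xv}^2\Gamma'_{vx},\qquad \frac1{\Gamma'_{xy}}=\frac1{g'_{xx}}+t_{xy}^2\Gamma'_{yx},\qquad g'_{xv}=-t_{xy}\Gamma'_{xy}g'_{yv}.\tag{4}$$
Here $y\approx x$, and in the last identity $y$ lies on the path from $x$ to $v$.

Finally, if $f:\mathbb C_+\to\mathbb C_+$ is holomorphic, then $\operatorname{Re}\sqrt{f/i}$ is positive, harmonic and comparable to $|f|^{1/2}$. By polarization, the resolvent of any real symmetric matrix satisfies
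$$\int|G_{xy}(E+i\eta)|^{1/2}\frac{dE}{1+E^2}=O(1),\qquad\eta\ge0,\tag{5}$$
with an absolute constant.

## 3. No singular spectrum on $\Sigma$

**Proposition 5.** After removing a deterministic null set from $\Sigma$, the measure $\mu_o|_\Sigma$ is almost surely absolutely continuous. Hence $\mu|_\Sigma=\rho(E)\,dE$.

*Proof.* **Step 1: a lower tail bound.** Let $\Gamma$ be the root Green function of a Galton–Watson branch conditioned to be infinite. Apply Fatou's theorem to the positive harmonic function $\mathbb E\operatorname{Re}\sqrt{\Gamma/i}$. It gives $\sup_{0<\eta\le1}\mathbb E|\Gamma(E+i\eta)|^{1/2}<\infty$ for almost every $E$. Fix such a regular $E\in\Sigma$, and put
$$P(t)=\sup_{0<\eta\le1}\mathbb P\big(\operatorname{Im}\Gamma(E+i\eta)\le t\big).$$
By (2), $P(t)\to0$ as $t\to0$.

Follow the branch from its root to the first vertex with two infinite child branches, along $v_1,\dots,v_L$. Then
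$$\operatorname{Im}\Gamma\ge|\Pi|^2(\operatorname{Im}\Gamma_1+\operatorname{Im}\Gamma_2).$$
Here $\Gamma_1,\Gamma_2$ are independent copies of $\Gamma$, and $\Pi$ is the product of the branch Green functions along the path.

The number $1/\Pi$ is a tridiagonal determinant. Its diagonal entry $b_j$ is $V_{v_j}-z$ minus the Green functions of the child branches off the path. So $|\Pi|^{-1}\le\prod_j(1+|b_j|)$. The length $L$ is geometric. Given $L$, the $b_j$ are independent and have a uniformly bounded moment of some positive order, by (A1) and (A2). Hence $\mathbb E|\Pi|^{-\beta}\le c$ for some $\beta>0$, uniformly in $\eta$. Consequently
$$P(t)\le ct^{\beta/8}+P(t^{3/4})^2.$$

Choose $t_0<1$ with $P(t_0)\le1/4$ and $ct_0^{\beta/16}\le1/4$. Then choose $0<\alpha\le\beta/16$ with $t_0^\alpha\ge1/2$. For $t_{j+1}=t_j^{4/3}$, induction gives $P(t_j)\le t_j^\alpha/2$. Thus $P(t)=O(t^{3\alpha/4})$.

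It follows that almost every $E\in\Sigma$ belongs, for some $n$, to the set $A_n$ of $E\in[-n,n]$ with
$$\sup_{0<\eta\le1}\mathbb E\,W(E+i\eta)^{-2}\le n,\qquad W=\sum_{j=1}^n\operatorname{Im}\Gamma_j,\tag{6}$$
where the $\Gamma_j$ are independent copies of $\Gamma$.

**Step 2: singular eigenfunctions have many zeros.** Poltoratski's theorem [Po] says that for $f\in L^1(\mu_o)$, the ratio of the Stieltjes transforms of $f\mu_o$ and $\mu_o$ tends to $f$ at $\mu_o^{\rm sing}$-almost every point. At almost all such points $g_{oo}\to\infty$. So
$$\psi^E_x=\lim_{\eta\downarrow0}\frac{g_{ox}(E+i\eta)}{g_{oo}(E+i\eta)}$$
exists and solves $(H-E)\psi^E=0$ with $\psi_o^E=1$.

Fix labels $y_1,\dots,y_n\ne o$, none an ancestor of another, with parents $x_j$. Condition on their presence and on their descendant trees being infinite. Their branch Green functions are then independent copies of $\Gamma$, which define $W$. We claim that almost surely
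$$\prod_j\psi^E_{x_j}=0\quad\text{for $\mu_o^{\rm sing}$-almost every }E\in A_n.$$

Otherwise, by Egorov's theorem, there is a compact null set $Z\subset A_n$ with $\mu_o(Z)>0$ on which $|g_{ox_j}/g_{oo}|\ge c>0$ for all $j$ and all small $\eta$. By (1), $\operatorname{Im}g_{oo}\ge c^2|g_{oo}|^2W$ there. Hence $\operatorname{Im}g_{oo}\le(c^2W)^{-1}$.

In each dyadic interval $J$ of length $\eta$ meeting $A_n$, fix a deterministic point $E_J\in A_n$. If $J$ meets $Z$, Harnack's inequality gives $\mu_o(J)\le c'\eta/W(E_J+i\eta)$. Therefore
$$\mu_o(Z)^2\le c'^2\Big(\sum_{J\cap Z\ne\emptyset}\eta\Big)\Big(\sum_J\eta\,W(E_J+i\eta)^{-2}\Big).$$
The first sum tends to zero. By (6) and Fatou's lemma, the second almost surely has a finite lower limit. This contradiction proves the claim.

**Step 3.** There are countably many choices of labels, and every ray contains infinitely many branch points. So for $\mu_o^{\rm sing}$-almost every $E\in\bigcup_n A_n$, the support of $\psi^E$ contains no ray. Its components are therefore finite, and each has $E$ as an eigenvalue.

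If $T$ is infinite, there are at least two such components, because a zero of $\psi^E$ cannot have exactly one nonzero neighbour. Given the shape of $T$, disjoint subtrees have independent potentials. A common eigenvalue must therefore be an atom of the mean eigenvalue distribution of one of countably many shapes. These atoms form a deterministic countable set.

If $T$ is finite, its eigenvalues lie in a deterministic countable set by (A3). Remove these two countable sets and $\Sigma\setminus\bigcup_nA_n$ from $\Sigma$. ∎

We also remove the nonregular energies from $\Sigma$.

## 4. The local law

**Lemma 6.** Let $F$ be $\mathsf G_N$ with $B_r(o)$ deleted, and let $a\neq b$ be vertices with given labels at distance $r+1$ from $o$. For an independent Cauchy variable $E$, we have $\mathbb E|G^F_{ab}(E+i\eta_N)|^{1/4}\to0$.

*Proof.* By (5), all Green entries below are tight, and it suffices to prove convergence in probability. Let $vv'$ be an independent uniform directed edge, and put $F'=F-vv'$.

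The Ward identity $\sum_y|G^F_{ay}|^2=\operatorname{Im}G^F_{aa}/\eta_N$ and (A1) show that the average of $|G^F_{av}|$ over the edge is $O\big((\operatorname{Im}G^F_{aa}/N\eta_N)^{1/2}\big)$. So $G^F_{av}$ and $G^F_{av'}$ tend to zero. The resolvent identity now gives $G^{F'}_{ay}-G^F_{ay}\to0$ for $y=b,v$.

Let $b'$ be the parent of $b$. Replace the edges $b'b,v'v$ by $b'v,v'b$. Off an event of probability $o(1)$, this is a measure-preserving involution. It fixes $F'$ and $a$, and interchanges $b$ and $v$. Thus $G^{F'}_{av}\to0$ implies $G^{F'}_{ab}\to0$. ∎

*Proof of Theorem 2.* **Step 1: stopping.** Put
$$\Phi_N(z)=\frac1N\sum_x\min(1,\operatorname{Im}G_{xx}(z)),\qquad \Phi(z)=\mathbb E\min(1,\operatorname{Im}g_{oo}(z)).$$
Let $z_t$ be an independent planar Brownian motion started at $i$, and let $E$ be its exit point on $\mathbb R$. Stop it when it first reaches height $\eta_N$ or satisfies $\Phi_N(z_t)\le\Phi(z_t)/2$. Call the stopped point $\zeta_N$. It does not depend on the root.

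Since $\Phi_N\to\Phi>0$ locally uniformly in probability, we have $\zeta_N\to E$ in probability. Brownian and vertical boundary limits of Herglotz functions agree almost surely, so $\Phi(\zeta_N)\to\Phi(E+i0)$. With probability tending to one, $\Phi_N(\zeta_N)\ge\Phi(\zeta_N)/2$.

Positive powers of the modulus of a holomorphic function are subharmonic. By optional stopping, (5) and Lemma 6 therefore give the corresponding bounds at $\zeta_N$. Pass to a subsequential limit in law $g'$ of $G(\zeta_N)$, jointly with $T$ and the Brownian path. By Schur's formula and Lemma 6, $g'$ has the form required of a Green matrix on every ball. The limit satisfies mass transport.

Write $g=g(E+i0)$. We shall prove that $g'=g$ on the event $\{E\in\Sigma\}$.

**Step 2: martingale identities.** Let $f$ be one of the functions $g_{xx}(z)$ or $\Gamma_{xy}(z)$, and let $f_N$ be its analogue on $\mathsf G_N$. Put $L_N=\log f_N-\log f_N(i)$, and define $L$ in the same way from $f$.

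Given the graph and tree, $L_N(z_t)$ and $L(z_t)$ are time-changed planar Brownian motions confined to the strip $|\operatorname{Im}w|<\pi$. Each moment of their suprema is thus bounded by an absolute constant. In particular, the limit $f'$ of $f_N(\zeta_N)$ is nonzero, so $g'$ is a Green matrix. Moreover,
$$\ell=\log f'-\log f(E+i0)$$
has bounded conditional moments given $T$.

Let $\tau$ be the first time at a fixed height $\delta$. Let $W$ be a bounded function of $T$ and of the path up to $\tau$. With probability tending to one, $\tau$ precedes our stopping time. Therefore
$$\lim_N\mathbb E[WL_N(\zeta_N)]=\lim_N\mathbb E[WL_N(z_\tau)]=\mathbb E[WL(z_\tau)]=\mathbb E[WL(E+i0)].$$
The same holds for a product of two such logarithms, which is again holomorphic. Since $\delta$ is arbitrary, any two of the variables $\ell$ satisfy
$$\mathbb E[\ell\mid E,T]=0,\qquad\mathbb E[\ell\tilde\ell\mid E,T]=0.\tag{7}$$
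There is no complex conjugate in (7).

**Step 3: positivity.** Let $\mathcal V_\kappa=\{x:\operatorname{Im}G_{xx}(\zeta_N)>\kappa\}$. We let $N\to\infty$ and then $\kappa\to0$.

- Since $\operatorname{Im}g'_{xx}$ is positive everywhere or nowhere, the expected number of boundary edges of $\mathcal V_\kappa$, divided by $N$, tends to zero.
- Since $g'$ is real on finite trees, $\mathbb E|\mathcal V_\kappa\setminus\mathcal C_N|=o(N)$.
- By the stopping rule, $|\mathcal V_\kappa|/N\ge\Phi(E+i0)/2-\kappa-o(1)$ in probability, and $\Phi(E+i0)>0$ on $\Sigma$.

By Lemma 4, on $\{E\in\Sigma\}$ the set $\mathcal V_\kappa$ contains all but a vanishing fraction of $\mathcal C_N$. Thus, almost surely, $\operatorname{Im}g'_{xx}>0$ for every $x$ when $E\in\Sigma$ and $T$ is infinite.

**Step 4: equality in Jensen's inequality.** Work on this event. For $x\approx y$ put
$$I_{xy}=t_{xy}^2\operatorname{Im}\Gamma_{xy}>0,\qquad h_{xy}=\frac{\operatorname{Im}\Gamma'_{xy}}{\operatorname{Im}\Gamma_{xy}},\qquad \ell_{xy}=\log\Gamma'_{xy}-\log\Gamma_{xy}.$$
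If $o$ is a branch point and $v\approx o$, then (4) gives
$$h_{ov}=e^{2\operatorname{Re}\ell_{ov}}\sum_{u\approx o,\,u\ne v}p_uh_{uo},\qquad p_u=\frac{I_{uo}}{\sum_{w\approx o,\,w\ne v}I_{wo}}.\tag{8}$$

Define a measure $\mathbb M$ by restricting to the event that $o$ is a branch point and giving each ordered pair $u\ne v$ of its kernel neighbours the weight $|g_{oo}|^2I_{uo}I_{vo}$. By (4) the total weight is at most one. Summing over $u$ gives
$$\frac{I_{ov}I_{vo}}{t_{ov}^2\,|1-t_{ov}^2\Gamma_{ov}\Gamma_{vo}|^2},$$
which is symmetric in $o$ and $v$. By mass transport, $h_{uo}$ and $h_{ov}$ have the same distribution under $\mathbb M$. Given everything else, $u$ has probabilities $p_u$.

By (8), $h_{ov}=0$ forces $h_{uo}=0$. These events have equal measure, so they agree almost everywhere. As $o$ has at least three kernel neighbours, its incoming ratios $h_{uo}$ are all zero or all positive. By Step 3 they are positive.

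Let $\Delta=\log h_{ov}-\log h_{uo}$. By (8), $\Delta\ge2\operatorname{Re}\ell_{ov}+\log p_u$. This lower bound is $\mathbb M$-integrable, because $-\sum_u p_u\log p_u\le\log d_o$.

If both logarithms in $\Delta$ are clipped to $[-n,n]$, their difference has integral zero. Its positive and negative parts increase to those of $\Delta$. Hence $\mathbb M[\Delta]=0$. Since $\mathbb M[\operatorname{Re}\ell_{ov}]=0$ by (7), we obtain
$$\mathbb M\Big[\log\sum_{u\ne v}p_uh_{uo}-\sum_{u\ne v}p_u\log h_{uo}\Big]=0.$$
By strict concavity, all incoming ratios at a branch point $x$ have a common value $h_x$.

**Step 5: conclusion.** Now (8) reads $h_y=e^{2\operatorname{Re}\ell_{xy}}h_x$. So $\ell_{xy}+\ell_{yx}$ is purely imaginary. By (7) its square has conditional mean zero, so it vanishes. Thus
$$\Gamma'_{xy}\Gamma'_{yx}=\Gamma_{xy}\Gamma_{yx}.$$

By the second identity in (4), $g'_{xx}\Gamma'_{yx}=g_{xx}\Gamma_{yx}$. The first identity reads $U_xg'_{xx}=1+\sum_y t_{xy}^2g'_{xx}\Gamma'_{yx}$. Since $U_x\ne0$, we get $g'_{xx}=g_{xx}$. By the third identity, $g'=g$ on all pairs of branch points. The rows and columns of $g'-g$ solve $(H-E)\psi=0$, so $g'=g$ everywhere.

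This holds for every subsequential limit. Hence $G_{xy}(\zeta_N)\to g_{xy}$ in probability on $\{E\in\Sigma\}$. Compare $G_{oo}(\zeta_N)$ with $G_{oo}(E+i\delta)$, average over the root, and let $\delta\to0$. This gives
$$\Phi_N(\zeta_N)\to\Phi(E+i0)>0\quad\text{on }\{E\in\Sigma\}.\tag{9}$$

So on this event the path is stopped at height $\eta_N$, except with probability $o(1)$. Let $E_N$ be its real part on first reaching that height. Then $E_N$ is independent of the graph, is Cauchy with scale $1-\eta_N$, and tends to $E$. By Lusin's theorem we may replace $E$ by $E_N$ in both $1_\Sigma(E)$ and $g(E+i0)$. This proves Theorem 2. ∎

## 5. Typical solutions are Gaussian

Following [BS], call a law $\nu$ of $(T,o,X)$, with $X:T\to\mathbb R^m$, *typical* if for every neighbourhood $\mathcal U$ of $\nu$,
$$\limsup_N\mathbb P(\text{some function on $\mathsf G_N$ has profile in }\mathcal U)>0.$$
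Write $\mathbb E_T$ for conditional expectation given $T$. By mass transport, the conditional law of $X$ does not depend on the choice of root.

**Proposition 7.** Let $E\in\Sigma$ and let $\nu$ be typical. Suppose that
$$(H-E)X=0,\qquad \mathbb E_TX_o=0,\qquad\mathbb E\Big(|X_o|+\sum_{a\sim o}|X_a|\Big)^2<\infty.$$
Then, given $T$, the field $X$ is Gaussian with covariance $C\otimes S_0$, for a deterministic $m\times m$ matrix $S_0$.

### A noisy observation

Let $z=E+i\eta$ with $\eta\ge0$. Given $T$, let $\phi$ be a centred Gaussian field with covariance $\operatorname{Im}g(z)\otimes I_m$, independent of $X$. For $0<s\le1$ and a finite subtree $B$, put
$$Y=\sqrt s\,X+\phi,\qquad\hat X^B=\mathbb E_T[X_B\mid Y_B].$$

For $\eta>0$, (1) shows that $\phi_B$ has density proportional to $e^{-Q_B/2}$, where
$$Q_B(\psi)=\sum_{x\in B}|(M\psi)_x|^2/\Lambda_x.$$
For $a\sim x$ put $q_{ax}(\psi)=|\psi_a+\Gamma_{ax}\psi_x|^2/\operatorname{Im}\Gamma_{ax}$. For a finite subtree $K$, let $\bar K$ be $K$ together with its neighbours. Then
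$$Q_{\{a,x\}}=q_{ax}+q_{xa},\qquad Q_{\bar K}(\psi)=\sum_{x\in K}\Big(\frac{|((H-z)\psi)_x|^2}{\eta}+\sum_{a\sim x,\,a\notin K}q_{ax}(\psi)\Big).\tag{10}$$

We need the limit $\eta\to0$. Let $\mathcal W_B$ be the space of restrictions to $B$ of real solutions of $(H-E)\psi=0$.

If $\Lambda_x=0$ at $\eta=0$, then by (2) all branches leaving $B$ at $x$ are finite. For $\psi\in\mathcal W_B$ we then have $(M\psi)_x=O(\eta)$, while $\Lambda_x\ge\eta$. So on $\mathcal W_B$ the form $Q_B$ converges to the sum of its terms with $\Lambda_x>0$ at $\eta=0$. For $B=\bar K$, this is the sum of the $q_{ax}$ over the infinite outer branches.

At $\eta=0$ the range of $C|_B$ lies in $\mathcal W_B$. Also, (1) gives $C|_B\,\overline M\Lambda^+M\psi=\psi$ on $\mathcal W_B$, where $\Lambda^+$ is the pseudoinverse. Hence the limiting $Q_B$ is positive definite on $\mathcal W_B$, and $\phi_B$ has density proportional to $e^{-Q_B/2}$ on $\mathcal W_B\otimes\mathbb R^m$.

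We also use a continuity fact. The second moments of $\hat X^B$ depend on $Q_B$ only through its restriction to a subspace containing $X_B$, since the $Q_B$-orthogonal projection of $Y_B$ onto that subspace is a sufficient statistic. They are continuous in this restriction and in $X_B\in L^2$. Indeed, let $\gamma$ be the standard Gaussian density on the subspace and let $L=(sQ_B)^{1/2}$ there. The second moment matrix is
$$\int\frac{v(y)v(y)^{\mathsf T}}{\mathbb E_T\gamma(y-LX_B)}\,dy,\qquad v(y)=\mathbb E_T[X_B\gamma(y-LX_B)].$$
The integrand is dominated by $\mathbb E_T[|X_B|^2\gamma(y-LX_B)]$, so generalized dominated convergence applies.

### The entropy argument

**Lemma 8.** Let $\eta=0$. For almost every $s$, the following holds almost surely. Let $K$ be a ball, let $x\in K$, and let $a\sim x$ lie outside $K$ and have an infinite branch. Then $\hat X^{\bar K}$ and $\hat X^{\{a,x\}}$ agree at $a$ and at $x$.

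*Proof.* **Step 1: truncation and blocks.** Fix $\eta>0$ and an integer $n$. Delete the edges at vertices of degree above $n$, and clip the potential and the coordinates of $X$ to $[-n,n]$. Until the end of Step 4, all objects refer to this truncated model, except that we still condition on the whole original tree. The covariance of $\phi$ is now bounded above and below.

Fix a radius $r_0\ge0$. Give the vertices independent fair bits, and include the bits in $T$. A *centre* is a vertex with bit $1$ such that all other bits within distance $2r_0$ are $0$. The *blocks* are the balls of radius $r_0$ around the centres and the remaining single vertices. Let $K_x$ be the block of $x$, and let $K=K_o$. For a function $f$ of finite subtrees, put
$$\mathcal B[f]=\mathbb E\Big[\frac{f(\bar K)}{|K|}-\frac12\sum_{a\sim o,\,a\notin K}f(\{a,o\})\Big].$$
For $f(B)=|B|$, mass transport gives $\mathcal B[f]=1$.

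Write $\operatorname{Ent}$ for Shannon entropy and $\operatorname{ent}$ for differential entropy. A subscript $T$ refers to the conditional law given $T$. We claim that at $s=1$,
$$\mathcal B[\operatorname{ent}_T(Y_B)]\ \ge\ m\Big(\tfrac12\log(2\pi e\eta)-\int\log|\lambda-z|\,d\mu(\lambda)\Big)\ =\ \mathcal B[\operatorname{ent}_T(\phi_B)].\tag{11}$$

**Step 2: the inequality in (11).** By typicality, along a subsequence there are sets of pairings of probability $e^{-o(N)}$, each pairing carrying a function $X_N$, whose profiles converge uniformly to $\nu$. By Fubini's theorem we may fix the bits on $[N]$ so that this remains true with the bits included.

Let $\sigma$ be uniform on such a set. Given $\sigma$, let $Y_N$ be $X_N$ plus Gaussian noise with covariance $\operatorname{Im}G(z)\otimes I_m$. Put $Z=\lfloor Y_N/\varepsilon\rfloor$. By the Gaussian Poincaré inequality, empirical averages of Lipschitz local functions of $Y_N$ have conditional variance $O(1/N)$. So the local statistics of $Z$ converge in probability to those of $\lfloor Y/\varepsilon\rfloor$ on the tree.

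*Types.* Fix a large $r$. Label each vertex of degree at most $r$ by its degree, its bit, and the cell of its potential in a finite partition of $\mathbb R$. These partitions refine as $r$ grows, generate the Borel sets, and have no endpoint at an atom of $V$.

For a half-edge $h$ of the original graph, let $\alpha(h)$ be the labelled and numbered tree of nonbacktracking paths of length at most $r$ behind $h$. Paths stop at vertices of degree above $r$, which are recorded only as "large". The *type* of $h$ is $t(h)=(\alpha(h),\alpha(\sigma h))$. There are finitely many types.

By induction on the depth, every pairing $\sigma'$ with $\alpha(\sigma'h)=\alpha(\sigma h)$ for all $h$ produces the same $\alpha$. So the set $\mathcal M(t)$ of pairings with type array $t$ consists exactly of those that match each half-edge to one of reversed type. The chain rule for relative entropy gives
$$\operatorname{Ent}(\sigma\mid t)\ge\mathbb E\log|\mathcal M(t)|-o(N).$$

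*Colours.* Colour a vertex $x$ by $c_x$, which records $K_x$, $\bar K_x$ and the values of $Z$ on $\bar K_x$, as seen from $x$ in the universal cover. Colour a half-edge $h$ from $x$ to $a$ by the following data $c(h)$, as seen from $h$:

- the values on $\bar K_x$, if $a\in K_x$;
- the values on $\{x,a\}$, if the edge joins different blocks;
- nothing, if the edge was deleted.

Vertex colours determine half-edge colours. Paired half-edges have the same colour, seen from opposite ends.

Suppose half-edges carry letters from a finite alphabet with a reversal, with $n_j$ copies of letter $j$. If there is a pairing that matches reversed letters, then by Stirling's formula the number of such pairings is
$$\exp\Big(\tfrac12\sum_jn_j\log(n_j/e)+O(\log N)\Big).$$
Apply this to the letters $t(h)$ and to the letters $(t(h),\bar c(h))$, where $\bar c$ is a finite coarsening of $c$.

Let $t_x$ consist of the label of $x$ and the types at $x$, or just "large". We have
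$$\operatorname{Ent}(\sigma\mid t)+\operatorname{Ent}(Z\mid\sigma)=\operatorname{Ent}(c\mid t)+\operatorname{Ent}(\sigma\mid c,t),$$
and $\operatorname{Ent}(c\mid t)\le N\operatorname{Ent}(c_o\mid t_o)$. Therefore
$$\frac1N\operatorname{Ent}(Z\mid\sigma)\le\operatorname{Ent}(c_o\mid t_o)-\frac{\sum_xd_x}{2N}\,\mathbb E\,\widehat{\operatorname{Ent}}\big(\bar c(h)\mid t(h)\big)+o(1),$$
where the hat refers to the empirical law over half-edges.

Let $N\to\infty$. The first entropy on the right converges, because $c_o$ has boundedly many integer coordinates with bounded second moments. Next remove the coarsening and let $r\to\infty$. The types increase to all of $T$. Since a block has one more vertex than it has edges, the right side tends to $\mathcal B[\operatorname{Ent}_T(\lfloor Y_B/\varepsilon\rfloor)]$.

On the other hand,
$$\operatorname{Ent}(Z\mid\sigma)+Nm\log\varepsilon\ge\operatorname{ent}(Y_N\mid\sigma)=\frac m2\,\mathbb E\log\det\big(2\pi e\operatorname{Im}G(z)\big).$$
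Divided by $N$, the right side tends to the middle term of (11). Finally, as $\varepsilon\to0$,
$$\operatorname{Ent}_T(\lfloor Y_B/\varepsilon\rfloor)+m|B|\log\varepsilon\to\operatorname{ent}_T(Y_B)$$
boundedly. This proves the inequality.

**Step 3: the equality in (11).** By (10), the density of $\phi_{\bar K}$ is proportional to the product of the densities on the stars centred in $K$, divided by those on the edges of $K$. That quotient is itself a probability density, as one sees by gluing the stars one at a time. So the two are equal, and we may assume that all blocks are single vertices.

By (1), the determinants of $\operatorname{Im}g$ on the star at $o$ and on the edge $\{a,o\}$ are, respectively,
$$\eta|g_{oo}|^2\prod_{a\sim o}\operatorname{Im}\Gamma_{ao},\qquad\frac{\operatorname{Im}\Gamma_{ao}\operatorname{Im}\Gamma_{oa}}{|1-\Gamma_{ao}\Gamma_{oa}|^2}.$$
By mass transport, $\mathcal B[\operatorname{ent}_T(\phi_B)]=m\big(\frac12\log(2\pi e\eta)+\operatorname{Re}\Xi(z)\big)$, where
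$$\Xi=\mathbb E\Big[\log g_{oo}+\frac12\sum_{a\sim o}\log(1-\Gamma_{ao}\Gamma_{oa})\Big].$$
Differentiating in $z$ and using mass transport again,
$$\partial_z\Xi=\mathbb E\Big[g_{oo}\Big(1+\sum_a\partial_z\Gamma_{ao}\Big)-\frac12\sum_a\big(g_{oo}\partial_z\Gamma_{ao}+g_{aa}\partial_z\Gamma_{oa}\big)\Big]=\mathbb Eg_{oo}.$$
Comparison at $i\infty$ gives $\operatorname{Re}\Xi=-\int\log|\lambda-z|\,d\mu$, as required.

**Step 4: estimation errors.** The Gaussian channel formula of [GSV] states that
$$\operatorname{ent}_T(X_B+\phi_B)-\operatorname{ent}_T(\phi_B)=\frac12\int_0^1\mathbb E_TQ_B(X-\hat X^B)\,ds.$$
Insert this and (10) into (11). By mass transport,
$$0\le\int_0^1\mathbb E\Big[\frac{|((H-z)(X-\hat X^{\bar K}))_o|^2}\eta+\sum_{a\sim o,\,a\notin K}\Big(q_{ao}(X-\hat X^{\bar K})-q_{ao}(X-\hat X^{\{a,o\}})\Big)\Big]ds.$$
Conditional expectations are orthogonal projections. Hence
$$\int_0^1\mathbb E\sum_{a\sim o,\,a\notin K}q_{ao}\big(\hat X^{\bar K}-\hat X^{\{a,o\}}\big)\,ds\le\frac1\eta\mathbb E|((H-z)X)_o|^2.\tag{12}$$

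**Step 5: limits.** Let $n\to\infty$. The right side of (12) tends to $\eta\,\mathbb E|X_o|^2$ by dominated convergence. The domination uses the moment hypothesis and the bound $|V_oX_o|\le|EX_o|+\sum_{a\sim o}|X_a|$. The Green functions converge by essential self-adjointness.

Given $T$, each term on the left has mean $\mathbb E_Tq_{ao}(\hat X^{\bar K})-\mathbb E_Tq_{ao}(\hat X^{\{a,o\}})$, to which the continuity fact applies. Use Fatou's lemma, first as $n\to\infty$ and then as $\eta\to0$. At $\eta=0$, every term with an infinite branch at $a$ vanishes.

For such a term, $q_{ao}$ is positive definite in the real pair $(\psi_a,\psi_o)$. The bits are independent of the tree and of $X$, and each ball of radius $r_0$ is a block with positive probability. As $r_0$ is arbitrary, the lemma follows. ∎

### Proof of Proposition 7

On a finite tree $X=0$ and $C=0$, so assume that $T$ is infinite. Take $\eta=0$, fix $s$ as in Lemma 8, and condition on $T$.

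The density $p_B$ of $Y_B$ on $\mathcal W_B\otimes\mathbb R^m$ is smooth and positive. Its logarithmic gradient with respect to $Q_B$ is $F^B(y)=\sqrt s\,\hat X^B(y)-y$. So Lemma 8 says that
$$F^{\bar K}(y)\big|_{\{a,x\}}=F^{\{a,x\}}(y_a,y_x).\tag{13}$$

**One branch point.** Let $K=\{x\}$, where $x$ is a branch point. Use the coordinates $y_x$ and $(y_v)_{v\approx x}$, which are constrained only by (3). By (13), $(F_x,F_v)$ depends only on $(y_x,y_v)$.

There are at least three vertices $v\approx x$, so $y_x$ and any two of the $y_v$ vary freely. Hence $F_x$ depends only on $y_x$.

Put $y'_v=y_v-C_{xv}y_x/C_{xx}$, so that $\sum_vt_{xv}y'_v=0$. The coordinates $y_x$ and $y'$ are $Q$-orthogonal, and in them $F_x=C_{xx}\,\partial_{y_x}\log p$. Thus $\log p$ is a function of $y_x$ plus a function of $y'$. In other words, $Y_x$ and $Y'$ are independent.

The gradient of the second function has components $f_v(y'_v)$. They satisfy $\sum_vt_{xv}f_v(y'_v)=0$ whenever $\sum_vt_{xv}y'_v=0$. Differentiating gives $Df_v(y'_v)=Df_w(y'_w)$ for $v\ne w$ and arbitrary arguments. So all these Jacobians equal one constant matrix.

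Therefore $Y'$ is Gaussian, and there is an $m\times m$ matrix $R_x$, independent of $v$, with
$$\operatorname{Cov}(Y'_v)=(C_{vv}-C_{xv}^2/C_{xx})R_x.$$

**Two branch points.** Put $\tilde Y_x=Y_x/\sqrt{C_{xx}}$. For $v\approx x$ let $\beta=C_{xv}/\sqrt{C_{xx}C_{vv}}\in(-1,1)$.

The variable $\xi=\tilde Y_v-\beta\tilde Y_x$ is Gaussian and independent of $\tilde Y_x$. By the same result at $v$,
$$\tilde Y_x-\beta\tilde Y_v=(1-\beta^2)\tilde Y_x-\beta\xi$$
is Gaussian. By Cramér's theorem $\tilde Y_x$ is Gaussian. Call its covariance $S_x$.

Computing the cross-covariance from both ends gives $\beta S_x=\beta S_v$. Also $S_v=\beta^2S_x+(1-\beta^2)R_x$. Hence $S_v=R_x$. In particular, branch points at kernel distance two have the same matrix $S_v$.

**The covariance is deterministic.** Root $T$ at a branch point, biased by its kernel degree. Draw a two-sided nonbacktracking random walk $(x_j)$ on the kernel through the root. By the branching property, cutting $T$ just after each $x_j$ gives an i.i.d. sequence of pieces.

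The matrix $S_{x_0}$ is a function of this sequence that is invariant under the shift by two. It is therefore a deterministic matrix $S$.

**Larger balls.** An edge $e$ with two infinite sides lies between consecutive branch points. So $Y_e$ is centred Gaussian with covariance $C|_e\otimes S$, and $F^e(y)=-S^{-1}y$.

Let $K$ be any ball around a branch point. By (13), $Q_{\bar K}(F^{\bar K}(y)+S^{-1}y)=0$. So $F^{\bar K}(y)=-S^{-1}y$, and $Y$ is Gaussian with covariance $C\otimes S$. Dividing characteristic functions proves the proposition, with $S_0=(S-I)/s$. ∎

## 6. Eigenvectors

By regularity of Lebesgue measure, the Lebesgue density theorem, and the theorems of Egorov and Lusin, it suffices to prove (a) and (b) on compact sets $A$ with two properties:

- There is a compact $A_0\subset\Sigma$ containing $A$, with $|A_0\cap[E-\delta,E+\delta]|\ge\delta$ for all $E\in A$ and all $\delta\le\delta_0$.
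- On $A$, the function $\rho$ is continuous and $E\mapsto g(E+i0)$ is continuous in probability.

Let $E$ be independent of the graph and roots, with a density bounded by $c\,1_A$. The density may depend on $N$. Put $y_k=N(\lambda_k-E)$. For $f\ge0$, and for weights $w_k\ge0$ attached to the eigenvectors independently of $E$,
$$\mathbb E\sum_kf(y_k)w_k\le c\,\|f\|_{L^1}\,\mathbb E\frac1N\sum_kw_k.\tag{14}$$

*Proof of Theorem 1(b).* **Each $y_m$ is tight.** If $|y_m|>L^2$, then
$$\Phi_N(E+iL/N)\le\sum_k\frac L{y_k^2+L^2}\le\frac mL+\sum_{|y_k|>L^2}\frac L{y_k^2}.$$
By (14), the last sum has mean $O(1/L)$. If $y_m$ were not tight, letting $L\to\infty$ slowly would contradict (9) with $\eta_N=L/N$.

**No mass is lost.** Let $\eta_N$ be as in Theorem 2. By weak convergence and Proposition 5,
$$\limsup_N\int_{A_0}\mathbb E\operatorname{Im}G_{oo}(t+i\eta_N)\,dt\le\pi\mu(A_0)=\int_{A_0}\mathbb E\,C_{oo}(t)\,dt.$$
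By Theorem 2 and Scheffé's lemma, $\operatorname{Im}G_{oo}(t+i\eta_N)$ converges in $L^1(1_{A_0}dt\otimes\mathbb P)$. So it is uniformly integrable.

Let $M_N\to\infty$ with $M_N\le N$, and take $\eta_N=\sqrt{M_N}/N$. Call $k$ *heavy* if $Nu_k(o)^2>M_N$ and $\lambda_k$ is within $R/N$ of $A$.

For heavy $k$ and large $N$, the set $A_0\cap[\lambda_k-\eta_N,\lambda_k+\eta_N]$ has measure at least $\eta_N/2$. On this set, the $k$th spectral term of $\operatorname{Im}G_{oo}$ is at least $u_k(o)^2/(2\eta_N)\ge\sqrt{M_N}/2$. Hence
$$\mathbb E\sum_{k\text{ heavy}}u_k(o)^2\le4\int_{A_0}\mathbb E\big[\operatorname{Im}G_{oo};\ \operatorname{Im}G_{oo}\ge\sqrt{M_N}/2\big]\,dt\to0.$$
Since $M_N$ was arbitrary, (14) shows that $Nu_k(o)^21_{|y_k|\le R}$ is uniformly integrable for each fixed $k$ and $R$.

**Identification.** By (14) the random profiles are tight. Let $(E,\nu)$ be a subsequential limit in law of $(E,\nu_{N,E})$. Almost surely, $\nu$ satisfies the hypotheses of Proposition 7:

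- The nontypical laws are covered by countably many open sets, each hit with probability tending to zero. So $\nu$ is typical.
- The eigenvalue equation passes to the limit.
- The weights $w_k=\sum_x(|u_k(x)|+\sum_{a\sim x}|u_k(a)|)^2$ have sum at most $\sum_x(d_x+1)^2=O(N)$. So (14) gives the moment condition.
- For a bounded continuous local function $f$ of the rooted graph, the weights $w_k=N^{-1}(\sum_xf(x)u_k(x))^2$ have sum at most $\|f\|_\infty^2$. So (14) gives $\mathbb E_\nu[fX_o]=0$. Countably many such $f$ give $\mathbb E_TX_o=0$.

Orthonormality and uniform integrability give $\mathbb E_\nu X_oX_o^{\mathsf T}=I$. Hence $S_0=I/(\pi\rho(E))$, and $\nu=\nu_E^m$. ∎

*Proof of Theorem 1(c).* It suffices to treat compact sets $A'\subset\mathbb R\setminus\Sigma$ on which $\mu$ is absolutely continuous. The expected integral over $A'$ of the sum in (c) is at most
$$2R\ \mathbb E\sum_{k:\,\operatorname{dist}(\lambda_k,A')\le R/N}\min\big(u_k(o)^2,M/N\big).$$

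Almost surely $\mu_o|_{A'}$ is singular. So, given $T$ and $\epsilon>0$, there is a continuous $f:\mathbb R\to[0,1]$ with
$$\int_{A'}f\,d\mu_o+M\int_{A'}(1-f)\,d\mu<\epsilon.$$
Use $\min(a,b)\le fa+(1-f)b$ and the weak convergence of the spectral measures. The last sum tends to zero in probability, and it is at most one. ∎

## 7. Eigenvalues

Let $E$ be as in Section 6, and put $x_k=\rho(E)y_k$. To prove (a), it suffices to show that $\sum_k\delta_{x_k}\Rightarrow\mathrm{Sine}_1$ for every such $E$. Indeed, if (a) failed on $A$, we could take $E$ uniform on sets of measure bounded below where the error has one sign and is bounded away from zero.

Pass to a subsequential limit of $(E,(y_k)_k)$. By (14) the limiting points $y_k$ have bounded intensity. So they are nonzero, and $\sum_ky_k^{-2}<\infty$ almost surely.

### Step 1: a resolvent block

Sample $n\ge3$ independent uniform directed edges. Let $\mathbf G(z)$ be the restriction of $G(z)$ to their $p=2n$ endpoints. Their neighbourhoods converge to $n$ independent trees, each made of two independent branches. Let $\mathbf g=\mathbf R+i\mathbf C$ be the corresponding block-diagonal restriction of the tree Green matrices at $E+i0$.

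Sampling edges reweights vertices by their degrees, which are uniformly integrable. So Theorems 2 and 1(b) apply. Entries between different edges are small by the Ward identity, as in Lemma 6. Since the sequence $\eta_N$ in Theorem 2 is arbitrary,
$$\lim_{L\to\infty}\limsup_N\mathbb P\big(\|\mathbf G(E+iL/N)-\mathbf g\|>\epsilon\big)=0.\tag{15}$$

By (5), the real symmetric matrix $\mathbf G(E)$ is tight. Pass to a joint limit, and call the limiting matrix $\mathbf G$. The limiting trees are independent of $(E,(y_k))$. Condition on all $p$ branches being infinite. Then $\mathbf C$ is positive definite, by (1) and (2).

By Theorem 1(b), the restriction $\psi_k$ of $\sqrt Nu_k$ to the endpoints has limit $(\mathbf C/\pi\rho)^{1/2}\gamma_k$. The $\gamma_k$ are independent standard Gaussian vectors in $\mathbb R^p$. They are independent of $E$, of the points and of the trees, because (b) holds conditionally on the graph.

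Put
$$c_L(y)=\frac1y-\frac y{y^2+L^2}=\frac{L^2}{y(y^2+L^2)}.$$
The spectral theorem gives
$$\mathbf G(E)-\operatorname{Re}\mathbf G(E+iL/N)=\sum_kc_L(y_k)\psi_k\psi_k^{\mathsf T}.$$
By (14), the terms with $|y_k|>R$ have total expected norm $O(L^2/R^2)$. So the series passes to the limit. With (15) we obtain, in probability,
$$\mathbf K_p:=\mathbf C^{-1/2}(\mathbf G-\mathbf R)\mathbf C^{-1/2}=\lim_{L\to\infty}\frac1{\pi\rho}\sum_kc_L(y_k)\gamma_k\gamma_k^{\mathsf T}.$$

Given the points, the centred part of this series converges in $L^2$ as $L\to\infty$. So the scalar part converges in probability, and
$$\pi\mathbf K_p=bI+\sum_k\frac{\gamma_k\gamma_k^{\mathsf T}-I}{x_k},\tag{16}$$
where $b$ is a function of $(E,(y_k))$.

Formula (16) defines $\mathbf K_p$ for every $p$, each matrix being a corner of the next. Given $E$, the matrix $\mathbf K_p$ is independent of the trees, and its law is invariant under orthogonal conjugation. Its Cayley transform
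$$\Theta_p=(\mathbf K_p-i)(\mathbf K_p+i)^{-1}$$
is symmetric and unitary.

### Step 2: one switching gives a non-real unitary symmetry

Exchange the terminal vertices of the first two sampled edges. Off an event of probability $o(1)$, this is a measure-preserving involution on simple graphs with marked edges. It adds to $H_N$ a fixed nonzero symmetric matrix $\Delta$ supported on the first four endpoints.

Take a joint limit with the switched objects, which we mark by tildes. The switched trees consist of the same $p$ branches, rearranged. The resolvent identity gives
$$\tilde{\mathbf G}=\mathbf G(I+\Delta\mathbf G)^{-1},\qquad\tilde{\mathbf g}=\mathbf g(I+\Delta\mathbf g)^{-1}.$$
The inverses exist, since for example $(I-\Delta\tilde{\mathbf G})(I+\Delta\mathbf G)=I$.

Let a block matrix $\begin{pmatrix}a_1&a_2\\a_3&a_4\end{pmatrix}$ act by $\mathbf K\mapsto(a_1\mathbf K+a_2)(a_3\mathbf K+a_4)^{-1}$. Then $\tilde{\mathbf K}_p=\Psi\cdot\mathbf K_p$, where
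$$\Psi=\tilde P^{-1}\begin{pmatrix}I&0\\\Delta&I\end{pmatrix}P,\qquad P=\begin{pmatrix}\mathbf C^{1/2}&\mathbf R\mathbf C^{-1/2}\\0&\mathbf C^{-1/2}\end{pmatrix}.$$

The matrix $\Psi$ is real symplectic. It fixes $iI$, because $P\cdot iI=\mathbf g$ and $\tilde P\cdot iI=\tilde{\mathbf g}$. Hence
$$\Psi=\begin{pmatrix}\alpha&\beta\\-\beta&\alpha\end{pmatrix},\qquad U=\alpha+i\beta\ \text{ is unitary},\qquad\tilde\Theta_p=U\Theta_pU^{\mathsf T}.$$
Here $-\beta=\tilde{\mathbf C}^{1/2}\Delta\mathbf C^{1/2}\ne0$, so $U$ is not real. Also, $U$ is the identity on the last $p-4$ coordinates.

The matrix $U$ is determined by $E$ and the trees. Given these, $\Theta_p$ and $\tilde\Theta_p$ both have the law of $\Theta_p$ given $E$ alone. From now on, condition on a typical value of $E$. We have shown that the closed group
$$\mathcal H=\{W\in\mathrm U(p):W\Theta_pW^{\mathsf T}\overset d=\Theta_p\}$$
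contains $\mathrm O(p)$ and such a matrix $U$.

### Step 3: invariance under $\mathrm{SU}(p)$

The Lie algebra of $\mathcal H$ is $\mathfrak{so}(p)\oplus i\mathfrak s$, where $\mathfrak s$ is an $\mathrm O(p)$-invariant space of real symmetric matrices. The traceless symmetric matrices form an irreducible representation. So either $\mathcal H\supset\mathrm{SU}(p)$, or $\mathfrak s$ consists of scalars.

In the second case $U$ normalizes $\mathfrak{so}(p)$, which is the traceless part of the Lie algebra. Then $U^{\mathsf T}U$ commutes with $\mathfrak{so}(p)$, so it is scalar. The last coordinates show that it equals $I$. Thus $U$ is real, a contradiction.

So $\mathcal H\supset\mathrm{SU}(p)$ for all even $p\ge6$. The action of $W\oplus1$ on $\mathbf K_{p+1}$ induces the action of $W$ on the corner $\mathbf K_p$. The invariance therefore holds for every $p$.

### Step 4: the determinant is uniform

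The group $\mathrm{SU}(p)$ acts transitively on the symmetric unitary matrices of a given determinant. So, given its determinant, $\Theta_p$ has the law of $e^{i\vartheta}WW^{\mathsf T}$, with $\vartheta$ fixed and $W$ Haar distributed in $\mathrm{SU}(p)$.

For $p\ge2$, the last diagonal entry $s_p$ of $\Theta_p$ is thus independent of $\det\Theta_p$. It has the law of $\sum_jv_j^2$, with $v$ uniform on the unit sphere of $\mathbb C^p$. By the central limit theorem, $\sqrt p\,s_p$ converges in law to a nondegenerate rotation-invariant complex Gaussian.

Since $((\mathbf K_p+i)^{-1})_{pp}=(1-s_p)/(2i)$, Cramer's rule gives
$$\det\Theta_{p-1}=-\omega_p\det\Theta_p,\qquad\omega_p=\frac{1-\bar s_p}{1-s_p}.$$

Fix an integer $j\ne0$. The variable $\sqrt p(\omega_p^j-1)$ has a nonconstant limit in law. By Fatou's lemma,
$$1-|\mathbb E\omega_p^j|^2=\operatorname{Var}(\omega_p^j)\ge c/p$$
for large $p$. By independence,
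$$|\mathbb E(\det\Theta_p)^j|\le\prod_{q>p}|\mathbb E\omega_q^j|=0.$$

So $\det\Theta_p$ is uniform on the circle. Together with Step 3, this shows that $\Theta_p$ has the law of the circular orthogonal ensemble, for every $p$.

### Step 5: recovering the points

Condition on $(x_k)$ and divide (16) by $p$. The difference between $\pi\mathbf K_p/p$ and $\sum_{k\le M}\gamma_k\gamma_k^{\mathsf T}/(px_k)$ has expected squared Hilbert–Schmidt norm tending to $\sum_{k>M}x_k^{-2}$. The vectors $\gamma_k/\sqrt p$, $k\le M$, are asymptotically orthonormal.

By Weyl's inequality, as $p\to\infty$ the reciprocals of the eigenvalues of $\pi\mathbf K_p/p$ converge vaguely, in probability, to $\sum_k\delta_{x_k}$.

These reciprocals are $-(p/\pi)\tan(\vartheta_j/2)$, where $e^{i\vartheta_j}$ are the eigenvalues of $\Theta_p$. For the circular orthogonal ensemble, the points $-p\vartheta_j/(2\pi)$ converge to $\mathrm{Sine}_1$ with intensity one [Me]. Hence $\sum_k\delta_{x_k}$ is that process. This proves Theorem 1(a). ∎

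*Proof of Corollary 3.* Choose a compact $A\subset\Sigma$ in the interior of $J$, with $\int_A\rho$ close to $\int_J\rho$. For fixed $R$ and large $N$, the number of $\epsilon$-Gaussian waves with eigenvalue in $J$ is at least
$$\frac N{2R}\int_A\#\{k:|\lambda_k-E|<R/N,\ u_k\text{ is an $\epsilon$-Gaussian wave}\}\,dE.$$
By (a) and (b), all eigenvectors in the window are $\epsilon$-Gaussian waves, outside a set of vanishing $dE\otimes\mathbb P$ measure. By (a) and the law of large numbers for $\mathrm{Sine}_1$, their number divided by $2R$ tends to $\rho(E)$ in measure, as $N\to\infty$ and then $R\to\infty$. ∎
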